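\documentclass[parskip=half]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\del}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\gb}{\overline{g}}
\newcommand{\Ub}{\overline{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ein}{Ein}
\DeclareMathOperator{\Real}{Re}

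\begin{document}
\title{Positivity of energy implies weak-strong uniqueness for the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Einstein equations make sense for continuous metrics with square integrable first derivatives, but the known uniqueness theorems for their Cauchy problem ask for much more.
We prove weak-strong uniqueness for all such metrics that are Hölder continuous with some positive exponent: a weak vacuum solution that agrees with a $C^{1,1}$ solution to the past of a spacelike hypersurface is isometric to it near that hypersurface.
No gauge or symmetry is assumed, and the weak metric only has to satisfy the dominant energy condition.
In particular, vacuum developments of class $C^2$ are locally geometrically unique.
The proof adapts Glöckle's method \cite{Gl} of deriving spacetime uniqueness from the energy condition on perturbed hypersurfaces.
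It also gives weak-strong uniqueness for entropy solutions of the Einstein-Euler system.
\end{abstract}

\section{Introduction}

Determinism in general relativity rests on a theorem of Choquet-Bruhat \cite{FB}.
Smooth vacuum initial data on an $n$-manifold $\Sigma$ are induced by a smooth vacuum spacetime, and any two such spacetimes are isometric near $\Sigma$.
This \emph{local geometric uniqueness} underlies the construction of the maximal globally hyperbolic development \cite{CBG}.
It is proved by passing to wave coordinates and comparing the two solutions in an energy estimate.
Both steps consume derivatives.

Far less is needed to state the equations.
Let $n\geq 2$, fix $\Lambda\in\R$ and denote by $\E(g)$ the tensor density $(\Ein^g+\Lambda g)^{\mu\nu}\sqrt{|\det g|}$ of a Lorentzian metric $g$ in dimension $n+1$.
If $\varphi$ is a symmetric $2$-tensor with compact support in a chart, one integration by parts gives
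\begin{equation}\label{eq:weak}
\langle\E(g),\varphi\rangle=\int \Bigl(A(g)(\del g,\del\varphi)+B(g)(\del g,\del g,\varphi)+\Lambda\tr^g(\varphi)\sqrt{|\det g|}\Bigr)\dd z,
\end{equation}
where $A(g)$ and $B(g)$ are multilinear forms depending smoothly on the matrix $g$.
This defines $\E(g)$ as a distribution for every Lorentzian metric $g\in C^0\cap W^{1,2}_{\mathrm{loc}}$, cf.~\cite{GT}.
We call such a metric \emph{weak}, and \emph{vacuum} if $\E(g)=0$.
Weak metrics describe impulsive gravitational waves, thin shells and fluid shocks.
They also form the class in which Christodoulou \cite{Ch2} formulates strong cosmic censorship, the conjecture that the maximal development generically has no extension.

The gap between the regularity needed to state the equations and that needed for the Cauchy problem was already noted by Hawking and Ellis \cite[Ch.~7]{HE}.
It leaves open whether the data determine the weak solution even inside the region where a smooth solution exists.

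\begin{question}[Weak-strong uniqueness]\label{q:ws}
Can a weak vacuum metric branch off from a smooth one along a spacelike hypersurface?
\end{question}

\begin{question}[Uniqueness of classical solutions]\label{q:cl}
Are two vacuum spacetimes of class $C^2$ with the same initial data isometric near the initial hypersurface?
\end{question}

Let us recall what is known.
In wave coordinates the equations are well posed in $H^s$ for $s>\frac n2+1$ \cite{HKM}, and geometric uniqueness for integers $s$ in this range is proved in \cite{Chr}.
For $n=3$, the theory in wave coordinates extends to $s>2$ by work of Klainerman and Rodnianski \cite{KR} and of Smith and Tataru \cite{ST}, with uniqueness among solutions that satisfy $\del g\in L^2_tL^\infty_x$.
The bounded $L^2$ curvature theorem \cite{KRS} controls the time of existence at $s=2$.
Rougher solutions have been shown to be unique within special classes: under symmetry assumptions \cite{Ch1,LS}, and, by Luk and Rodnianski \cite{LR1,LR2}, in a double null gauge with additional regularity in the angular directions.
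In all of these results, both competitors have to lie in the class for which the estimates are derived.
To the best of our knowledge, neither question has been answered, and Question~\ref{q:ws} is open even for competitors of class $C^1$.

We will compare a vacuum metric with all weak metrics that obey an energy condition.
Write $\odot$ for the symmetrized tensor product, normalized by $\omega\odot\omega=\omega\otimes\omega$.
A weak metric $g$ satisfies the \emph{dominant energy condition} (DEC) if
\begin{equation}\label{eq:dec}
\langle\E(g),f\,\omega\odot\omega'\rangle\geq0
\end{equation}
for all $0\leq f\in C_c^\infty$ and all smooth $1$-forms $\omega,\omega'$ that are timelike and lie in the same half of the light cone on the support of $f$.
For smooth $g$ this is the usual condition on $\Ein^g+\Lambda g$, and vacuum metrics satisfy it trivially.

We call a metric \emph{strong} if it lies in $W^{2,p}_{\mathrm{loc}}$ for some $p>n+1$.
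This includes all $C^{1,1}$ metrics.
Manifolds and hypersurfaces are smooth, spacetimes are time-oriented, and isometries are $C^1$ diffeomorphisms of class $W^{2,2}_{\mathrm{loc}}$.
Such maps preserve the notion of a weak metric, the vacuum equation and the DEC (Lemma~\ref{lem:inv}).

\begin{maintheorem}\label{thm:vac}
Let $(M,\gb)$ be a strong vacuum spacetime of dimension $n+1\geq3$ and $\Sigma$ a spacelike hypersurface that divides $M$ into a past part $M^-$ and a future part.
Let $g$ be a metric on $M$ of class $C^{0,\alpha}_{\mathrm{loc}}\cap W^{1,2}_{\mathrm{loc}}$ for some $\alpha\in(0,1)$.
Assume that
\begin{itemize}
\item $g$ satisfies the DEC, and
\item $g=\gb$ on $M^-$.
\end{itemize}
Then there are open neighborhoods $O,O'$ of $\Sigma$ and an isometry $(O,\gb)\to(O',g)$ that is the identity on $O\cap M^-$.
In particular, $g$ is vacuum near $\Sigma$.
\end{maintheorem}

Thus the answer to Question~\ref{q:ws} is no for every Hölder continuous weak metric, however small the exponent.
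This covers all Lipschitz metrics.
It also covers all metrics in $C^0_tH^s_x\cap C^1_tH^{s-1}_x$ with $s>\frac n2$, which is the whole range above the scaling exponent.
The last sentence of the theorem extends the local form of the conservation theorem \cite[Sec.~4.3]{HE} to these metrics.
We do not treat the endpoint $\alpha=0$, and we make no claim about two solutions that are both merely weak.

The second assumption is the weak way of saying that $g$ has the same initial data as $\gb$.
Whenever the second fundamental form of $g$ exists as a trace, it reduces to the familiar matching condition (Lemma~\ref{lem:junction}).
This leads to a positive answer to Question~\ref{q:cl}.

\begin{corollary}\label{cor:classical}
Let $(\overline M,\gb)$ be a strong vacuum spacetime and $(M,g)$ a DEC spacetime of class $C^1$.
Suppose that both contain $\Sigma$ as a spacelike hypersurface, with the same induced metric and second fundamental form.
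Then there is a time-orientation preserving isometry between neighborhoods of $\Sigma$ that fixes $\Sigma$.
In particular, vacuum spacetimes of class $C^{1,1}$ are locally determined by their initial data.
\end{corollary}

For Lipschitz metrics the isometry can be continued until one of the two spacetimes comes to an end.

\begin{corollary}\label{cor:global}
Let $\Sigma$ be closed and let $\gb$ be a smooth vacuum metric on $(t_-,t_+)\times\Sigma$ with spacelike slices and timelike $\del_t$.
Let $(M,g)$ be a locally Lipschitz DEC spacetime that admits a smooth function with timelike gradient.
Suppose that $t_-<t_0<t_1<t_+$ and that $\Psi\colon(t_-,t_1)\times\Sigma\to M$ is a local isometry for which $\Psi([t_0,t_1)\times\Sigma)$ is relatively compact.
Then $\Psi$ extends to a local isometry on $(t_-,t_2)\times\Sigma$ for some $t_2>t_1$.
\end{corollary}

Our starting point is an idea of Glöckle \cite{Gl}, who proves uniqueness of smooth DEC extensions for certain pp-wave data without using any evolution equation.
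He pushes $\Sigma$ slightly into the future near one point.
The new hypersurface inherits the DEC and carries the old data outside a small set, so an initial data rigidity theorem applies to it.
Varying the hypersurface then determines the spacetime.
For a slice of Minkowski space, the relevant rigidity theorem is the equality case of the positive mass theorem (see \cite{HKLZ} and the references there).

Two things prevent us from using this argument directly.
A weak metric does not induce meaningful constraint quantities on a single hypersurface.
Moreover, general vacuum data are not rigid, since they admit compactly supported vacuum deformations \cite{CS}.
What survives is the positivity of the energy at second order, which goes back to Brill and Deser \cite{BD} and Isaacson \cite{Isa} and was used for rough perturbations by Green and Wald \cite{GW}.
Heuristically, on each perturbed hypersurface it bounds the $W^{1,2}$-norm squared of $h=g-\gb$, modulo gauge, by a defect that is linear in $h$.
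We average this over the family of perturbed hypersurfaces.
The average makes sense for weak metrics, and the Bianchi identity makes the averaged defect vanish.
All cubic error terms contain an undifferentiated factor $h$, so that smallness in $C^0$ absorbs them.

The resulting estimate is a relative of the relative entropy method of Dafermos \cite{Da} and DiPerna \cite{DP} and of Struwe's uniqueness theorem for wave maps \cite{Str}.
In those works an entropy or energy inequality has to be imposed on the weak solution.
In vacuum, the field equations already contain the inequality that we need.
In the presence of a fluid, the two mechanisms can be combined, as we now describe.

We use the variables of Ruggeri and Strumia \cite{RS}.
A \emph{fluid state} is a pair $U=(b,a)$, where $a\in\R$ and $b$ is a covector such that $\beta=b^\sharp$ is future-timelike.
The temperature is $\theta=(-g(\beta,\beta))^{-1/2}$, the velocity is $\theta\beta$ and the chemical potential is $a\theta$.
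An equation of state is a smooth pressure function $P(\theta,a)$.
With $\Pi^\mu(g,U)=P\beta^\mu\sqrt{|\det g|}$, the densities of energy-momentum, particle current and entropy current are
\begin{equation}\label{eq:fluid}
\T^{\mu\nu}=\frac{\del\Pi^\mu}{\del b_\nu},\qquad \J^\mu=\frac{\del\Pi^\mu}{\del a},\qquad \Sc^\mu=\Pi^\mu-\T^{\mu\nu}b_\nu-a\J^\mu .
\end{equation}
Thus $\T$ describes a perfect fluid with pressure $P$ and energy density $\theta\del_\theta P-P$.
We make the standard convexity assumption that, for the Minkowski metric, the Hessian of $\Pi^0$ with respect to $U$ is positive definite.
It holds, for example, for the relativistic ideal gas, where $\Pi^0$ is the integral of $e^{a+b(k)}\,\dd k^1\cdots\dd k^n$ over the mass shell.

An \emph{entropy solution} of the Einstein-Euler system consists of a weak metric $g$ and a measurable field $U$, locally taking values in a compact set of fluid states, such that
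\[
\E(g)=\T,\qquad \del_\mu\J^\mu=0,\qquad \del_\mu\Sc^\mu\geq0
\]
in the sense of distributions.
For smooth solutions, the last relation is an equality.
Solutions with shocks and Lipschitz metrics have been constructed for barotropic fluids in spherical symmetry \cite{GrT}.
We are not aware of an earlier weak-strong uniqueness theorem for self-gravitating fluids without symmetry.

\begin{maintheorem}\label{thm:euler}
Let $(M,\gb,\Ub)$ be a smooth solution of the Einstein-Euler system in dimension $n+1\geq3$ and $\Sigma$ a spacelike hypersurface that divides $M$ into a past part $M^-$ and a future part.
Let $(g,U)$ be an entropy solution on $M$ with $g\in C^{0,\alpha}_{\mathrm{loc}}$ for some $\alpha\in(0,1)$, and assume that $(g,U)=(\gb,\Ub)$ on $M^-$.
Then there are open neighborhoods $O,O'$ of $\Sigma$ and an isometry $\Psi\colon(O,\gb)\to(O',g)$ that is the identity on $O\cap M^-$ and satisfies $\Psi^*U=\Ub$ almost everywhere.
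\end{maintheorem}

The proofs occupy three sections.
In Section~\ref{sec:gauge} we replace wave coordinates, which lose regularity, by a gauge that gains a full derivative and still depends only on the past.
Section~\ref{sec:estimate} contains the averaged rigidity estimate, which holds without any field equation.
In Section~\ref{sec:unique} we bring in the perturbed hypersurfaces and deduce the main theorems and the corollaries.
Three facts about rough metrics and coordinate changes are collected in the appendix.

\section{Constructing a causal gauge}\label{sec:gauge}

In this section and the next we work in coordinates $z=(t,x)\in\R\times\R^n=\R^d$, where $d=n+1$.
The Minkowski metric is denoted by $\eta$, and $|\cdot|$ is the Euclidean norm of the components of a tensor.
Let $\Omega$ be the open ball of radius $5$ around the origin and
\[
D=\{0\leq t\leq2,\ |x|\leq 2+t\}\subseteq\Omega .
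\]

\begin{setup}\label{set}
Let $\gb\in W^{2,p}(\Omega)$, $p>d$, and $g\in C^{0,\alpha}(\Omega)\cap W^{1,2}(\Omega)$ be Lorentzian metrics such that
\begin{itemize}
\item $h=g-\gb$ is supported in $D$, and
\item $\|g-\eta\|_{C^{0,\alpha}}\leq\eps$ and $\|\gb-\eta\|_{C^{0,\alpha}}\leq\eps$.
\end{itemize}
We extend $h$ by zero to $\R^d$.
No smallness is assumed in $W^{1,2}$.
\end{setup}

For $\lambda>0$ and $\xi\in\R^d$ we write $\zeta=\xi-i\lambda\,\dd t$ and
\[
\widehat u(\zeta)=\int e^{-i\zeta\cdot z}u(z)\,\dd z,\qquad \|u\|_\lambda^2=\int e^{-2\lambda t}|u|^2\,\dd z=\int|\widehat u(\zeta)|^2\,\dd\xi,
\]
where the measure $\dd\xi$ includes the factor $(2\pi)^{-d}$.
Since $|\zeta|^2=|\xi|^2+\lambda^2$, we have
\begin{equation}\label{eq:hardy}
\lambda\|u\|_\lambda\leq\|\del u\|_\lambda\qquad\text{and}\qquad\|\del(e^{-\lambda t}u)\|_{L^2}\leq\|\del u\|_\lambda
\end{equation}
whenever $e^{-\lambda t}u\in W^{1,2}(\R^d)$.

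The gauge is defined by a left inverse of the operator $Y\mapsto\Lie_Y\eta$ whose kernel is supported in a future cone.
Representation formulas of this kind are due to K.~T.~Smith \cite{Sm}.
Kernels with conical support were applied to the constraint equations by Mao and Tao \cite{MT}.

\begin{lemma}\label{lem:kernel}
There is a smooth matrix-valued function $K$ on $\R^d\setminus\{0\}$, homogeneous of degree $1-d$ and supported in $\{|x|\leq t\}$, such that $K*\Lie_Y\eta=Y$ for every compactly supported $C^1$ vector field $Y$.
For all $\lambda>0$, $\xi\in\R^d$ and $Z\in\mathbb C^d$ it satisfies
\begin{equation}\label{eq:Khat}
|\widehat K(\zeta)|\leq C|\zeta|^{-1},\qquad \widehat K(\zeta)(2i\,\zeta\odot Z^\flat)=Z .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth function $\varrho$ on the unit sphere with integral $1$ and support in $\{|x|<t\}$.
For $u\in C_c^\infty$ and a unit vector $v$ we have $u(z)=\int_0^\infty s\,v^\mu v^\nu\del_\mu\del_\nu u(z-sv)\,\dd s$.
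Averaging over $v$ gives
\[
u=E^{\mu\nu}*\del_\mu\del_\nu u,\qquad E^{\mu\nu}(z)=\varrho(z/|z|)\,z^\mu z^\nu|z|^{-d}.
\]
If $k=\Lie_Y\eta$, then $2\del_\mu\del_\nu Y_\rho=\del_\mu k_{\nu\rho}+\del_\nu k_{\mu\rho}-\del_\rho k_{\mu\nu}$, where the index of $Y$ is lowered with $\eta$.
We therefore define $K$ by
\[
(K*k)_\rho=\del_\mu E^{\mu\nu}*k_{\nu\rho}-\tfrac12\del_\rho E^{\mu\nu}*k_{\mu\nu}.
\]
Then $K*\Lie_Y\eta=Y$ holds for smooth $Y$, and for $C^1$ fields by approximation.
As $e^{-\lambda t}K$ is integrable, transforming this identity gives the second part of \eqref{eq:Khat}.

For the first part, note that $|e^{-i\zeta\cdot z}|\leq1$ on the support of $K$, and split $K$ by a smooth cutoff at $|z|\sim|\zeta|^{-1}$.
The inner piece has $L^1$-norm at most $C|\zeta|^{-1}$.
In the outer piece we integrate by parts twice in a direction $\mu$ with $|\zeta_\mu|\geq|\zeta|/\sqrt d$.
This bounds its transform by $C|\zeta|^{-2}\int_{|z|\geq1/|\zeta|}|z|^{-1-d}\,\dd z\leq C|\zeta|^{-1}$.
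\end{proof}

\begin{proposition}\label{prop:gauge}
Assume Setup~\ref{set} with $\eps$ sufficiently small in terms of $n$ and $\alpha$.
Then there is a diffeomorphism $\Psi\in C^{1,\alpha}\cap W^{2,2}$ of $\Omega$ that is the identity outside $D$ and satisfies $\|\Psi-\mathrm{id}\|_{C^{1,\alpha}}\leq C\eps$ and
\[
K*(\Psi^*g-\gb)=0\quad\text{on }\{t<1\}.
\]
The pair $(\Psi^*g,\gb)$ satisfies Setup~\ref{set} with $C\eps$ in place of $\eps$.
Here $C$ depends only on $n$ and $\alpha$.
\end{proposition}

\begin{proof}
Let $Y\in C^{1,\alpha}\cap W^{2,2}$ be supported in $D$, with $\|Y\|_{C^{1,\alpha}}\leq\frac12$.
Then $\Psi=\mathrm{id}+Y$ is a diffeomorphism of $\R^d$.
It fixes the complement of $D$ pointwise, so it preserves $D$ and $\Omega$.
The tensor
\[
N(Y)=\Psi^*g-\gb-\Lie_Y\eta=\eta(\del Y,\del Y)+\Psi^*(g-\eta)-(\gb-\eta)
\]
is supported in $D$.
By the product and chain rules,
\begin{align*}
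\|N(Y)\|_{C^{0,\alpha}}&\leq C\bigl(\|Y\|_{C^{1,\alpha}}^2+\eps\bigr),\\
\|N(Y)\|_{W^{1,2}}&\leq C\bigl(\|Y\|_{C^{1,\alpha}}+\eps\bigr)\|Y\|_{W^{2,2}}+C\bigl(\|g-\eta\|_{W^{1,2}}+\|\gb-\eta\|_{W^{1,2}}\bigr).
\end{align*}
Fix a smooth function $\chi_1(t)$ that equals $1$ for $t\leq1$ and $0$ for $t\geq2$.
If $k$ is supported in $D$, then so is $\chi_1\,(K*k)$, because $K$ is supported in $\{|x|\leq t\}$.
On such tensors, $k\mapsto\chi_1\,(K*k)$ is a pseudodifferential operator of order $-1$.
It is therefore bounded from $C^{0,\alpha}$ to $C^{1,\alpha}$ and from $W^{1,2}$ to $W^{2,2}$, see \cite[Ch.~VI]{Ste}.

Choose $C_0=C_0(n,\alpha)$ large, then $\eps$ small, and finally $R$ large.
The estimates show that $Y\mapsto-\chi_1\,(K*N(Y))$ preserves the set
\[
\bigl\{Y \,:\, \operatorname{supp}Y\subseteq D,\ \|Y\|_{C^{1,\alpha}}\leq C_0\eps,\ \|Y\|_{W^{2,2}}\leq R\bigr\}.
\]
This set is convex and compact in $C^1$, and on it the $C^0$ and $C^1$ topologies coincide.
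If $Y_j\to Y$ in $C^1$, then $N(Y_j)\to N(Y)$ uniformly.
Since $K$ is locally integrable, the map is continuous.
Schauder's theorem provides a fixed point $Y$.
On $\{t<1\}$ it satisfies $K*(\Psi^*g-\gb)=Y+K*N(Y)=0$.
The remaining assertions follow from the estimates for $N(Y)$.
\end{proof}

\section{An averaged rigidity estimate}\label{sec:estimate}

We now estimate $h$ in the gauge just constructed.
In Setup~\ref{set}, the distribution
\[
\D=\E(g)-\E(\gb)
\]
is supported in $D$.
By \eqref{eq:weak}, it is a continuous linear functional on the symmetric $2$-tensors of class $C^0\cap W^{1,2}$ on $\Omega$, with no condition on their support.
Note also that $\E(\gb)\in L^p$.

Fix a constant vector $V_0$ that is future-timelike for $\eta$.
From now on, $c$ and $C$ denote positive constants that depend only on $n$, $\alpha$ and $V_0$.
Constants $C'$ may depend on all given fields but not on $\lambda$, and $o(1)$ refers to $\lambda\to\infty$.

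\begin{theorem}\label{thm:estimate}
Assume Setup~\ref{set} with $\eps$ sufficiently small in terms of $n$, $\alpha$ and $V_0$, and suppose that $K*h=0$ on $\{t<1\}$.
Let $V$ be a smooth vector field on $\overline\Omega$ with $|V-V_0|\leq\eps$, and put $X=\frac1{4\lambda}e^{-2\lambda t}V$.
Then for every sufficiently large $\lambda$ there is a continuous symmetric $2$-tensor $\psi$ with
\begin{equation}\label{eq:psi}
\|\psi\|_{L^\infty}\leq C'\lambda^{-\alpha},\qquad\|\psi\|_{W^{1,2}}\leq C',\qquad\|\psi\|_\lambda\leq C\lambda^{-1}\|\del h\|_\lambda
\end{equation}
such that
\begin{equation}\label{eq:main}
c\,\|\del h\|_\lambda^2+\bigl\langle\D,\Lie_X\gb-e^{-2\lambda t}\psi\bigr\rangle+\int\E(\gb)\cdot\Lie_Xh\,\dd z\leq C'e^{-2\lambda}.
\end{equation}
\end{theorem}

To see what this means, take $\gb=\eta$, $\Lambda=0$ and $V=\del_t$.
Then $\Lie_X\gb=e^{-2\lambda t}\dd t^2$.
For smooth $g$ with lapse $N$ and energy density $\rho$ on the slices $\Sigma_t$, we have
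\[
\langle\D,\Lie_X\gb\rangle=\int e^{-2\lambda t}\int_{\Sigma_t}\rho\,N^{-1}\,\mathrm{dvol}\,\dd t .
\]
Up to small corrections, \eqref{eq:main} then says that a nontrivial compactly supported perturbation of the flat slices has negative energy density on average.

We first treat the quadratic part of \eqref{eq:main}.
Let $L$ be the linearized Einstein operator at $\eta$, so that $\langle Lh,\varphi\rangle=\int A(\eta)(\del h,\del\varphi)\,\dd z$, and write $\widehat{Lh}=L(\zeta)\widehat h$.
Let $A'(\eta)h$ be the derivative of $A$ at $\eta$ in the direction $h$.
We set
\[
Q_\varphi(h)=\int\Bigl([A'(\eta)h](\del h,\del\varphi)+B(\eta)(\del h,\del h,\varphi)\Bigr)\dd z,\qquad \sigma=-\dd t\odot\eta(V_0,\cdot).
\]
By Parseval's identity,
\begin{equation}\label{eq:parseval}
-Q_{e^{-2\lambda t}\sigma}(h)=\int q(\zeta,\widehat h(\zeta))\,\dd\xi,
\end{equation}
where, with $*$ denoting complex conjugation,
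\[
q(\zeta,H)=\Real\Bigl(2\lambda\,[A'(\eta)H^*](i\zeta\otimes H,\dd t\otimes\sigma)-B(\eta)(\zeta\otimes H,\zeta^*\otimes H^*,\sigma)\Bigr).
\]
As in the theory of compensated compactness \cite{Ta}, the sign of $q$ only matters on the kernel of $L(\zeta)$.

\begin{lemma}\label{lem:symbol}
There are $c_1,C_1>0$, depending only on $n$ and $V_0$, such that
\[
c_1|\zeta|^2|H|^2\leq q(\zeta,H)+C_1\Bigl(|\zeta|^{-2}|L(\zeta)H|^2+|\zeta|^4|\widehat K(\zeta)H|^2\Bigr)
\]
for all $\lambda>0$, $\xi\in\R^d$ and all complex symmetric $2$-tensors $H$.
\end{lemma}

\begin{proof}
All terms are homogeneous of degree two in $\zeta$ and in $H$.
If the claim fails, there are $\zeta_j$ and $H_j$ of unit norm with
\[
q(\zeta_j,H_j)+j\bigl(|L(\zeta_j)H_j|^2+|\widehat K(\zeta_j)H_j|^2\bigr)<\tfrac1j .
\]
Since $q$ is bounded on unit vectors, $L(\zeta_j)H_j\to0$ and $\widehat K(\zeta_j)H_j\to0$.
A subsequence converges to a pair $\zeta=\xi-i\lambda\,\dd t$, $H$ of unit norm with $\lambda\geq0$, $L(\zeta)H=0$ and $q(\zeta,H)\leq0$.

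The limit $H$ is not \emph{pure gauge}, that is, not of the form $2i\,\zeta\odot Z^\flat$.
Otherwise $2i\,\zeta_j\odot Z^\flat-H_j\to0$, and \eqref{eq:Khat} would give $Z=\lim\widehat K(\zeta_j)H_j=0$.

As $d\geq3$, the equation $L(\zeta)H=0$ means that the symbol of the linearized Ricci tensor vanishes:
\[
\eta^{-1}(\zeta,\zeta)\,H=2\,\zeta\odot v(H),\qquad v(H)=H(\zeta^\sharp,\cdot)-\tfrac12\tr^\eta(H)\,\zeta .
\]
Since $H$ is not pure gauge, it follows that $\eta^{-1}(\zeta,\zeta)=0$ and $v(H)=0$.
The first equation reads $(\xi_0-i\lambda)^2=\xi_1^2+\dots+\xi_n^2$.
Hence $\lambda=0$, and $\zeta=\xi$ is a real lightlike covector.
Now $q(\xi,H)$ is the sum of the values of $q(\xi,\cdot)$ on the real and imaginary parts of $H$, and both parts lie in the kernel of $v$.
We reach a contradiction once we show the following: for real $H$ with $v(H)=0$, we have $q(\xi,H)\geq0$, with equality only if $H$ is pure gauge.

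Since $\xi_0\neq0$, we can write $H=H_0+2\,\xi\odot Z^\flat$ with $Z$ real and $H_0(\del_t,\cdot)=0$.
As $\xi$ is lightlike, $v(H_0)=v(H)=0$.
Evaluating this on $\del_t$ gives $\tr^\eta(H_0)=0$, and then $H_0(\xi^\sharp,\cdot)=0$.
Put $u=\xi\cdot z$ and consider the periodic metrics
\[
g_s=\eta+sH\cos u,\qquad g_s^0=\eta+sH_0\cos u .
\]
For the rest of this proof we take $\Lambda=0$, which does not affect $A$, $B$ or $q$.
By \eqref{eq:weak}, $\E(g_s)\cdot\sigma$ differs from $B(g_s)(\del g_s,\del g_s,\sigma)$ by the divergence of a periodic vector field.
Its mean over a period is therefore
\begin{equation}\label{eq:mean}
-\tfrac12s^2q(\xi,H)+O(s^3).
\end{equation}
The pullback of $g_s^0$ under $z\mapsto z+sZ\sin u$ differs from $g_s$ by a periodic term $s^2k+O(s^3)$.
This term changes $\E$ by $s^2Lk+O(s^3)$, and $Lk$ has mean zero.
Moreover, $\E(g^0_s)=O(s^2)$, so the pullback changes it only by $O(s^3)$.
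We may thus compute \eqref{eq:mean} from $g^0_s$.

The metric $g_s^0$ is a plane wave with wavefront metric $\gamma(u)=\mathrm{id}+sH_0\cos u$.
Its scalar curvature vanishes, and its Ricci tensor is
\[
-\Bigl(\tfrac12\bigl(\tr\gamma^{-1}\gamma'\bigr)'+\tfrac14\tr\bigl((\gamma^{-1}\gamma')^2\bigr)\Bigr)\,\xi\otimes\xi .
\]
This is of order $s^2$ and has mean $-\frac18s^2|H_0|^2\,\xi\otimes\xi+O(s^3)$.
Comparing with \eqref{eq:mean}, we find
\[
q(\xi,H)=\tfrac14|H_0|^2\,\sigma(\xi^\sharp,\xi^\sharp)=\tfrac14|H_0|^2\,\xi(\del_t)\,\xi(V_0).
\]
The product $\xi(\del_t)\,\xi(V_0)$ is positive because $\xi$ is lightlike and both vectors are future-timelike.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
Abbreviate
\[
I=\|\del h\|_\lambda^2,\qquad I_L=\int|\zeta|^{-2}|L(\zeta)\widehat h|^2\,\dd\xi\leq CI .
\]
The function $\del^2(K*h)$ is a Calderón-Zygmund transform of $\del h$, so it lies in $L^2(\R^d)$.
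It vanishes for $t<1$, whence $\|\del^2(K*h)\|_\lambda^2\leq C'e^{-2\lambda}$.
Integrating Lemma~\ref{lem:symbol} and using \eqref{eq:parseval}, we obtain
\begin{equation}\label{eq:garding}
c_1I+Q_{e^{-2\lambda t}\sigma}(h)-C_1I_L\leq C'e^{-2\lambda}.
\end{equation}
It remains to relate the second and third terms to $\D$.

\emph{Step 1: The term $I_L$.}
Let $G$ be the decaying fundamental solution of $2\lambda^2-\sum_\mu\del_\mu^2$ on $\R^d$, and define $\psi_0=G*Lh$ componentwise.
The function $G$ decays like $e^{-\sqrt2\lambda|z|}$, and $|\del^2G|\leq C|z|^{-d}e^{-\lambda|z|}$.
The formula
\[
\del_\mu\del_\nu(G*h)(z)=\int\del_\mu\del_\nu G(z')\bigl(h(z-z')-h(z)\bigr)\dd z'
\]
shows that $\psi_0$ is continuous with $|\psi_0|\leq C\lambda^{-\alpha}\|h\|_{C^{0,\alpha}}$.
The ordinary Fourier transform gives $\|\psi_0\|_{W^{1,2}}\leq C\|h\|_{W^{1,2}}$.
Furthermore,
\[
\widehat{\psi_0}(\zeta)=\frac{L(\zeta)\widehat h(\zeta)}{|\zeta|^2-2i\lambda\xi_0},
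\]
and $2\lambda|\xi_0|\leq|\zeta|^2$.
It follows that
\begin{equation}\label{eq:psi0}
\lambda^2\|\psi_0\|^2_\lambda\leq\|\del\psi_0\|_\lambda^2\leq I_L,\qquad\langle Lh,e^{-2\lambda t}\psi_0\rangle\geq\tfrac12I_L .
\end{equation}
In particular, $\psi=2C_1\psi_0$ satisfies \eqref{eq:psi}.

Since $\del\gb$ is bounded, \eqref{eq:weak} implies for every test tensor $\varphi$ that
\[
|\langle\D-Lh,\varphi\rangle|\leq\int\Bigl(\bigl(C\eps|\del h|+C'|h|\bigr)|\del\varphi|+C'\bigl(|\del h|^2+|\del h|+|h|\bigr)|\varphi|\Bigr)\dd z .
\]
We insert $\varphi=e^{-2\lambda t}\psi_0$.
The term with $|\del h|^2$ is at most $C'\lambda^{-\alpha}I$, by the bound on $|\psi_0|$.
The other terms are at most $(C\eps+C'\lambda^{-1})I$, by the Cauchy-Schwarz inequality, \eqref{eq:hardy} and \eqref{eq:psi0}.
Hence
\begin{equation}\label{eq:step1}
\langle\D,e^{-2\lambda t}\psi\rangle\geq C_1I_L-(C\eps+o(1))I .
\end{equation}

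\emph{Step 2: The term $Q$.}
Now let $\varphi=\Lie_X\gb$. Explicitly,
\begin{equation}\label{eq:phi}
\varphi=e^{-2\lambda t}\varphi_0,\qquad\varphi_0=-\dd t\odot\gb(V,\cdot)+\tfrac1{4\lambda}\Lie_V\gb .
\end{equation}
Thus $\varphi_0$ is continuous, with
\begin{equation}\label{eq:phibounds}
|\varphi_0-\sigma|\leq C\eps+C'\lambda^{-1},\qquad|\del\varphi_0|\leq C'+C'\lambda^{-1}|\del^2\gb| .
\end{equation}
We expand $\langle\D,\varphi\rangle$ in $h$ using \eqref{eq:weak}.
The linear term is
\begin{equation}\label{eq:bianchi}
\frac{\dd}{\dd s}\Big|_{s=0}\langle\E(\gb+sh)-\E(\gb),\Lie_X\gb\rangle=-\int\E(\gb)\cdot\Lie_Xh\,\dd z .
\end{equation}
Indeed, both sides involve $X$ only on the support of $h$, so we may cut off $X$ near $\del\Omega$.
For smooth $\gb$ and $h$, the contracted Bianchi identity gives $\langle\E(\gb+sh),\Lie_X(\gb+sh)\rangle=0$, and \eqref{eq:bianchi} is the derivative of this identity.
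The general case follows by mollification, since both sides are continuous in $(\gb,h)\in W^{2,p}\times W^{1,2}$.

By Taylor's theorem, what remains of $\langle\D,\varphi\rangle$ after subtracting the linear term differs from $Q_\varphi(h)$ by at most
\[
\int\Bigl(\bigl(C\eps|h||\del h|+C'|h|^2\bigr)|\del\varphi|+\bigl(C\eps|\del h|^2+C'|h||\del h|+C'|h|^2\bigr)|\varphi|\Bigr)\dd z .
\]
In view of \eqref{eq:phibounds}, both this quantity and $|Q_\varphi(h)-Q_{e^{-2\lambda t}\sigma}(h)|$ are bounded by
\[
\int e^{-2\lambda t}\Bigl((C\eps+C'\lambda^{-1})\bigl(|\del h|^2+\lambda^2|h|^2\bigr)+C'\lambda^{-1}|\del^2\gb|\,|h|\bigl(|\del h|+|h|\bigr)\Bigr)\dd z .
\]
The Hölder and Sobolev inequalities together with \eqref{eq:hardy} give
\[
\bigl\||\del^2\gb|\,h\bigr\|_\lambda\leq\|\del^2\gb\|_{L^d}\,\|e^{-\lambda t}h\|_{L^{2d/(d-2)}}\leq C'\sqrt I .
\]
Applying \eqref{eq:hardy} once more, we conclude that
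\begin{equation}\label{eq:step2}
\langle\D,\Lie_X\gb\rangle+\int\E(\gb)\cdot\Lie_Xh\,\dd z\leq Q_{e^{-2\lambda t}\sigma}(h)+(C\eps+o(1))I .
\end{equation}

Subtract \eqref{eq:step1} from \eqref{eq:step2} and use \eqref{eq:garding}.
For $\eps$ small and $\lambda$ large, the error terms add up to at most $\frac12c_1I$.
This gives \eqref{eq:main} with $c=\frac12c_1$.
\end{proof}

\section{Local uniqueness of weak solutions}\label{sec:unique}

To apply Theorem~\ref{thm:estimate}, we choose the level sets of $t$ so that they reach into the future of $\Sigma$ only near one point.
They play the role of the perturbed hypersurfaces of \cite{Gl}.
Such a bent foliation and the limit $\lambda\to\infty$ are also familiar from the uniqueness theorems of Holmgren and Carleman.

\begin{proof}[Proof of Main Theorem~\ref{thm:vac}]
\emph{Step 1: Localization.}
Let $z_0\in\Sigma$.
Choose coordinates $(y^0,y)$ centered at $z_0$ in which $\Sigma=\{y^0=0\}$, $M^-=\{y^0<0\}$ and $\gb(z_0)=\eta$.
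By continuity, also $g(z_0)=\eta$.
For $\kappa,r\in(0,1)$ we define new coordinates $(t,x)$ by
\[
y^0=r(t-\kappa|x|^2),\qquad y=rx,
\]
and we multiply both metrics by $r^{-2}$.
This replaces $\Lambda$ by $r^2\Lambda$ and preserves the DEC.
If $\kappa$ and $r$ are small, both metrics are defined on $\overline\Omega$ and are as close to $\eta$ in $C^{0,\alpha}(\Omega)$ as we wish.
Their difference is supported in $\{t\geq\kappa|x|^2\}$.

Fix a cutoff function $\chi_0$ that equals $1$ on $\{|t|\leq1,|x|\leq1\}$ and is supported in $\{|t|\leq2,|x|\leq2\}$.
The metric $g_1=\gb+\chi_0(g-\gb)$ coincides with $g$ on $\{t<\kappa\}$, and $(g_1,\gb)$ satisfies Setup~\ref{set}.
Let $\Psi$ be the diffeomorphism that Proposition~\ref{prop:gauge} provides for this pair, and put
\[
g_2=\Psi^*g_1,\qquad h=g_2-\gb,\qquad\D=\E(g_2)-\E(\gb),\qquad\tau=\kappa/6 .
\]
Since $\Psi$ is the identity for $t\leq0$ and $|\del(\Psi-\mathrm{id})|\leq\frac12$, it maps $\{t<3\tau\}$ into $\{t<\kappa\}$.
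So $g_2=\Psi^*g$ on $\{t<3\tau\}$, and Theorem~\ref{thm:estimate} applies to $(g_2,\gb)$.

Let $\chi(t)\geq0$ be smooth, equal to $1$ for $t\leq2\tau$ and supported in $\{t<3\tau\}$.
If $\varphi_1$ is bounded in $C^0\cap W^{1,2}$ independently of $\lambda$, then
\begin{equation}\label{eq:tail}
|\langle\D,(1-\chi)e^{-2\lambda t}\varphi_1\rangle|\leq C'\lambda e^{-4\lambda\tau}.
\end{equation}

\emph{Step 2: The energy condition.}
Take $V=V_0=\del_t$.
By \eqref{eq:psi}, \eqref{eq:phi} and \eqref{eq:phibounds},
\[
\Lie_X\gb-e^{-2\lambda t}\psi=e^{-2\lambda t}\varphi_1,\qquad|\varphi_1-\dd t^2|\leq C\eps+o(1),
\]
and $\varphi_1$ is bounded in $C^0\cap W^{1,2}$.
Fix a basis $\omega^0,\dots,\omega^n$ of constant covectors with sum $\dd t$ that are timelike for $\eta$ and lie in the same half of the light cone.
For small $\eps$ the same is true for $g_2$.
Write $\varphi_1=\sum_{i,j}f_{ij}\,\omega^i\odot\omega^j$ with $f_{ij}=f_{ji}$.
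All coefficients of $\dd t^2$ in this expansion equal $1$, so the $f_{ij}$ are positive for small $\eps$ and large $\lambda$.

Since $\gb$ is vacuum, $\D=\E(g_2)$, and this distribution is supported in $D$.
By Lemma~\ref{lem:inv}, $g_2$ satisfies the DEC on $\{t<3\tau\}$, and
\[
\langle\D,\chi e^{-2\lambda t}\varphi_1\rangle\geq0 .
\]
Now \eqref{eq:main} and \eqref{eq:tail} yield
\[
c\,e^{-2\lambda\tau}\int_{\{t<\tau\}}|\del h|^2\,\dd z\leq c\,\|\del h\|_\lambda^2\leq C'\lambda e^{-4\lambda\tau}.
\]
Letting $\lambda\to\infty$, we obtain $h=0$, that is, $\Psi^*g=\gb$ on $\Omega\cap\{t<\tau\}$.

\emph{Step 3: Patching.}
We claim that $\Psi$ is the identity on the connected open set $\Omega^-=\Omega\cap\{t<\tau\}\cap M^-$.
The points of $\Omega^-$ near which $\Psi$ is the identity form an open set, which contains those with $t<0$.
A limit point $z\in\Omega^-$ of this set is fixed by $\Psi$.
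As $g=\gb$ near $z$, the map $\Psi$ is an isometry of $\gb$ on a ball around $z$, and Lemma~\ref{lem:iso} shows that it is the identity there.
This proves the claim.

So every point of $\Sigma$ has a neighborhood with an isometry from $\gb$ to $g$ that is the identity on the past side.
By Lemma~\ref{lem:iso}, any two of these agree near each point of $\Sigma$ at which both are defined.
They therefore combine to a local isometry on a neighborhood of $\Sigma$.
It restricts to the identity of $\Sigma$, so it is injective on a smaller neighborhood.
\end{proof}

For the fluid, the relative entropy takes the place of the energy condition.

\begin{proof}[Proof of Main Theorem~\ref{thm:euler}]
We carry out Step~1 of the previous proof.
Along with the metrics, we rescale the covectors $b$ and $\overline b$ by $r^{-1}$, so that the Einstein equation becomes $\E=r^2\T$.
We take $V=\overline\beta$, and let $V_0$ be its value at the origin, which does not depend on $\kappa$ and $r$.
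Then $|V-V_0|$ is as small as we wish.

To simplify notation, we write $g$ for $g_2$.
We write $U$ for the field that equals $\Psi^*U$ on $\{t<3\tau\}$ and $\Ub$ elsewhere.
Then $u=U-\Ub$ is supported in $D$.
The pair $(g,U)$ is an entropy solution on $\{t<3\tau\}$, by Lemma~\ref{lem:inv} and because the divergence of a vector density is natural under $C^1$ diffeomorphisms.
If $\eps$ is small, $U$ and $\Ub$ take values in a compact convex set on which $\Pi$ is smooth and $\del_U^2\Pi^0$ is uniformly positive definite, for all metrics that are $\eps$-close to $\eta$.

Let $w=\frac1{4\lambda}e^{-2\lambda t}$, so that $X=w\overline\beta$.
At each point of $\Omega$ we consider the function
\[
F(g,U)=\tfrac12\T(g,U)\cdot\Lie_X\gb+\J(g,U)\cdot\dd(w\overline a)+\Sc(g,U)\cdot\dd w .
\]
By \eqref{eq:fluid} and \eqref{eq:phi}, with $\overline\nabla$ the connection of $\gb$,
\begin{equation}\label{eq:F}
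F=e^{-2\lambda t}\Bigl(-\tfrac12\bigl(\Pi^0+\del_U\Pi^0\cdot(\Ub-U)\bigr)+\tfrac1{4\lambda}\,\del_U\Pi^\mu\cdot\overline\nabla_\mu\Ub\Bigr).
\end{equation}

We compute the derivative of $F$ at $(\gb,\Ub)$.
The $U$-derivative of the first summand in \eqref{eq:F} vanishes there.
That of the second is a multiple of $\del_U^2\Pi^\mu\cdot\overline\nabla_\mu\Ub=\overline\nabla_\mu(\overline\T{}^{\mu\nu},\overline\J{}^\mu)$, which is zero by the Euler equations.
Hence $\del_UF=0$ at $(\gb,\Ub)$, and we may compute the $g$-derivative while keeping the vector $\beta=\overline\beta$ and $a=\overline a$ fixed.
Regard $\mathcal P=P\sqrt{|\det g|}$ as a function of $(g,\beta,a)$.
Then \eqref{eq:fluid} is equivalent to
\[
\T=2\,\del_g\mathcal P,\qquad\J=(\del_a\mathcal P)\,\beta,\qquad\Sc=-(\beta\cdot\del_\beta\mathcal P+a\,\del_a\mathcal P)\,\beta .
\]
Since $\Lie_X\overline\beta=-\overline\beta(w)\,\overline\beta$, this shows that at $(g,\overline\beta,\overline a)$ we have
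\[
F=\del_g\mathcal P\cdot\Lie_X\gb+\del_\beta\mathcal P\cdot\Lie_X\overline\beta+\del_a\mathcal P\cdot\Lie_X\overline a .
\]
Differentiate this at $g=\gb$ in the direction $h$.
The Hessian of $\mathcal P$ is symmetric, and $\del_g\mathcal P$ depends naturally on $(g,\beta,a)$.
So the result is $\Lie_X(\del_g\mathcal P)\cdot h=\frac12\Lie_X\overline\T\cdot h$.

Next, convexity gives
\[
\Pi^0(\gb,\Ub)-\Pi^0(\gb,U)-\del_U\Pi^0(\gb,U)\cdot(\Ub-U)\geq c'|u|^2
\]
for some $c'>0$ independent of $\lambda$.
The other second order terms in the expansion of the bracket in \eqref{eq:F} are bounded by $C'(|h|^2+|h||u|+\lambda^{-1}|u|^2)$.
For large $\lambda$ we thus have
\begin{equation}\label{eq:relent}
F(g,U)-F(\gb,\Ub)-\tfrac12\Lie_X\overline\T\cdot h\geq e^{-2\lambda t}\bigl(\tfrac14c'|u|^2-C'|h|^2\bigr).
\end{equation}

Particle conservation and the entropy inequality say that
\[
\int(\J-\overline\J)\cdot\dd(\chi w\overline a)\,\dd z=0,\qquad\int(\Sc-\overline\Sc)\cdot\dd(\chi w)\,\dd z\leq0 .
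\]
Moreover, $\E(\gb)=r^2\overline\T$ on $\Omega$ and $\D=r^2(\T-\overline\T)$ on $\{t<3\tau\}$.
As in \eqref{eq:tail}, inserting or removing the factor $\chi$ costs at most $C'\lambda e^{-4\lambda\tau}$.
We integrate \eqref{eq:relent} and use $\int\Lie_X\overline\T\cdot h\,\dd z=-\int\overline\T\cdot\Lie_Xh\,\dd z$ to get
\[
\langle\D,\Lie_X\gb\rangle+\int\E(\gb)\cdot\Lie_Xh\,\dd z\geq\tfrac12r^2c'\|u\|_\lambda^2-C'\|h\|_\lambda^2-C'\lambda e^{-4\lambda\tau}.
\]
Finally, $|\T-\overline\T|\leq C'(|h|+|u|)$ and \eqref{eq:psi} give
\[
|\langle\D,e^{-2\lambda t}\psi\rangle|\leq C'\lambda^{-1}\bigl(\|h\|_\lambda+\|u\|_\lambda\bigr)\|\del h\|_\lambda+C'\lambda e^{-4\lambda\tau}.
\]
Inserting both estimates into \eqref{eq:main} and using \eqref{eq:hardy}, we obtain
\[
\|\del h\|_\lambda^2+\|u\|_\lambda^2\leq C'\lambda e^{-4\lambda\tau}
\]
for all large $\lambda$.
Hence $h$ and $u$ vanish on $\{t<\tau\}$.
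Step~3 of the previous proof applies without change.
\end{proof}

We turn to the corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
Near a point of $\Sigma$, we use coordinates $(s,x)$ on both spacetimes that agree on $\Sigma=\{s=0\}$ and in which the future side is $\{s>0\}$.
Both future unit normals are $C^1$ along $\Sigma$.
If $v$ is an $\R^d$-valued $C^1$ function of $x$ and $\varrho$ is a mollifier, the map
\[
(s,x)\longmapsto(s,x)+s\int v(x-sy)\varrho(y)\,\dd y
\]
is $C^2$, as one sees by moving one derivative onto $\varrho$.
It fixes $\Sigma$ and sends $\del_s$ to $\del_s+v$ there.
We choose $v$ so that the unit normal of $\gb$ is sent to that of $g$.
After pulling back, $g$ is still $C^1$ and equals $\gb$ along $\Sigma$.

By Lemma~\ref{lem:junction}, the metric that equals $\gb$ for $s\leq0$ and $g$ for $s\geq0$ satisfies the assumptions of Main Theorem~\ref{thm:vac}.
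This gives an isometry on the future side that agrees with the identity to first order along $\Sigma$.
Reversing the time-orientation gives one on the past side, and the two fit together.

In terms of the original spacetimes, we have found a local isometry that fixes $\Sigma$ and matches the future unit normals.
Two such maps differ by an isometry of $\gb$ that agrees with the identity to first order along $\Sigma$.
If we replace the latter by the identity on either side of $\Sigma$, it remains an isometry, so it is the identity near $\Sigma$ by Lemma~\ref{lem:iso}.
The local isometries therefore patch together as before.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
The control of $\dd\Psi$ by parallel transport is as in Sbierski's work on Lipschitz extensions \cite{Sb}.
Equip both manifolds with auxiliary Riemannian metrics, and let $\nabla$ and $|\cdot|$ refer to them.
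The Christoffel symbols of $g$ are bounded on the closure of $\Psi([t_0,t_1)\times\Sigma)$.
Their transformation law shows that $\Psi$ is locally $C^{1,1}$ and that
\begin{equation}\label{eq:gronwall}
|\nabla_Y\dd\Psi|\leq C'\bigl(|Y|+|\dd\Psi(Y)|\bigr)|\dd\Psi|
\end{equation}
almost everywhere on $[t_0,t_1)\times\Sigma$.

If $f$ has timelike gradient, then $|Y|\leq C'|\dd f(Y)|$ for all causal vectors $Y$ over a compact set.
So the timelike curves $t\mapsto\Psi(t,x)$, $t_0\leq t<t_1$, have uniformly bounded Riemannian length.
Grönwall's lemma and \eqref{eq:gronwall} with $Y=\del_t$ now bound $\dd\Psi$.
Then \eqref{eq:gronwall} shows that $\Psi$ is $C^{1,1}$ up to $t=t_1$.
Its differential is still a linear isometry there, so $\Psi$ extends a little beyond $t_1$ as a $C^{1,1}$ local diffeomorphism.

The pullback of $g$ under this extension is a Lipschitz DEC metric that equals $\gb$ for $t<t_1$.
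We apply Main Theorem~\ref{thm:vac} to the compact hypersurface $\{t_1\}\times\Sigma$ and compose the extension with the resulting isometry.
\end{proof}

\appendix
\section{Rough metrics and coordinate changes}

This appendix supplies the three auxiliary facts used above.
They are of a standard nature, and we include the proofs because of the low regularity.

\begin{lemma}\label{lem:inv}
Let $g$ be a weak metric and $\Psi$ a $C^1$ diffeomorphism of class $W^{2,2}_{\mathrm{loc}}$.
Then $\Psi^*g$ is a weak metric, and $\langle\E(\Psi^*g),\Psi^*\varphi\rangle=\langle\E(g),\varphi\rangle$ for all compactly supported $\varphi\in C^0\cap W^{1,2}$.
If $g$ satisfies the DEC, then \eqref{eq:dec} also holds for $f,\omega,\omega'$ of class $C^0\cap W^{1,2}$, and $\Psi^*g$ satisfies the DEC.
\end{lemma}

\begin{proof}
By the chain rule, $\Psi^{-1}$ has the same regularity as $\Psi$, and pullback by either map is continuous on tensors of class $C^0\cap W^{1,2}_{\mathrm{loc}}$.
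The expression \eqref{eq:weak} is jointly continuous in $g$ and $\varphi$ with respect to $C^0\cap W^{1,2}$, as long as the support of $\varphi$ stays in a fixed compact set.
The identity holds when all objects are smooth.
Mollifying $\Psi$ extends it to smooth $g,\varphi$ and general $\Psi$, and mollifying $g$ and $\varphi$ then gives the general case.
Mollification preserves $f\geq0$, and being timelike is an open condition.
This proves the assertion about \eqref{eq:dec}, and the last claim follows from it.
\end{proof}

\begin{lemma}\label{lem:iso}
Let $\Theta$ be an isometry between connected open subsets of a spacetime with a strong metric.
If $\Theta$ is the identity on a nonempty open set, then it is the identity.
\end{lemma}

\begin{proof}
It suffices to work in a small coordinate ball around a limit point of the interior of the fixed point set.
Differentiating the isometry equation gives
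\[
\del_\mu\del_\nu\Theta^\rho=\Gamma^\iota_{\mu\nu}\,\del_\iota\Theta^\rho-(\Gamma^\rho_{\iota\kappa}\circ\Theta)\,\del_\mu\Theta^\iota\,\del_\nu\Theta^\kappa
\]
almost everywhere.
The Christoffel symbols $\Gamma$ are continuous, so $\Theta$ is $C^2$.
Since $\Gamma\in W^{1,p}$, there is $m\in L^p$ with $|\Gamma(z)-\Gamma(z')|\leq(m(z)+m(z'))|z-z'|$ for $z,z'$ outside a null set \cite{Ha}.
Thus $Y=\Theta-\mathrm{id}$ satisfies $|\del^2Y|\leq m'(|Y|+|\del Y|)$ almost everywhere, with an integrable function $m'$.
In each direction, $m'$ is integrable on almost every line.
By Grönwall's lemma and continuity, $Y$ vanishes on every segment in the ball that starts in the interior of its zero set.
So it vanishes on the ball.
\end{proof}

The last lemma is a form of Israel's junction condition \cite{Isr}.

\begin{lemma}\label{lem:junction}
In coordinates $(s,x)$, let $\gb$ be a strong vacuum metric for which $\Sigma=\{s=0\}$ is spacelike.
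Let $g$ be a metric of class $C^{0,\alpha}\cap W^{1,2}$ on $\{s\geq0\}$ that satisfies the DEC for $s>0$, and assume that $s\mapsto\del g(s,\cdot)\in L^1_{\mathrm{loc}}$ is continuous up to $s=0$.
Suppose that $g=\gb$ along $\Sigma$ and that both metrics induce the same second fundamental form.
Then the metric $\widetilde g$ that equals $\gb$ for $s\leq0$ and $g$ for $s\geq0$ is of class $C^{0,\alpha}\cap W^{1,2}$ and satisfies the DEC.
\end{lemma}

\begin{proof}
The regularity is clear.
The derivatives of $g-\gb$ along $\Sigma$ vanish, so the trace of $\del(g-\gb)$ on $\Sigma$ has the form $\dd s\otimes H$.
Equality of the second fundamental forms means that $H$ vanishes on $T\Sigma\otimes T\Sigma$.
Hence $H=\dd s\odot\omega$ for some $1$-form $\omega$.

Let $\chi_\delta=\chi(s/\delta)$, where $0\leq\chi\leq1$ is compactly supported and equals $1$ near $0$.
For a smooth test tensor $\varphi$, formula \eqref{eq:weak} gives
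\[
\lim_{\delta\to0}\langle\E(\widetilde g)-\E(\gb),\chi_\delta\varphi\rangle=-\int_\Sigma A(\gb)(\dd s\otimes H,\dd s\otimes\varphi)\,\dd x .
\]
Up to sign, the integrand is the principal symbol of $\E$ at the covector $\dd s$, applied to $H$ and paired with $\varphi$.
It vanishes because $H$ is pure gauge.
Thus $\langle\E(\widetilde g),\varphi\rangle$ is the limit of $\langle\E(\widetilde g),(1-\chi_\delta)\varphi\rangle$.
For the test tensors in \eqref{eq:dec}, these numbers are nonnegative.
\end{proof}

\end{document}
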